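\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}

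\title{Simple singularities and spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a compact-preserving localization from modules over a Dynkin Ginzburg algebra to modules over a connective dg algebra, we show that, after mutations, it simply deletes vertices.

Viterbo restriction to a neighborhood of a closed exact Lagrangian in the corresponding Milnor fiber is such a localization, provided the Maslov class vanishes. We deduce this vanishing from Gabriel's theorem.

Consequently, every closed connected exact Lagrangian in the Milnor fiber of a simple singularity of complex dimension at least three is a homotopy sphere, and is isomorphic in the Fukaya category to a vanishing cycle. Nothing is assumed about its Maslov class, orientability, or fundamental group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

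The Milnor fiber of a simple singularity is a plumbing of copies of $T^*S^n$ along a Dynkin diagram of type $A$, $D$ or $E$. It contains many closed exact Lagrangians: the cores of the plumbing, and their images under products of Dehn twists in the cores and inverses of these twists. We call all of these \emph{vanishing cycles}. They are spheres, and one would like to know whether any other manifold can occur. For the diagram $A_1$, this is the homotopy form of Arnold's nearby Lagrangian conjecture for $S^n$. In this article we answer the question, up to homeomorphism, for every diagram.

\begin{theorem}[\ref{thm:sphere}, \ref{cor:cycles}]\label{thm:main}
Let $X$ be the Milnor fiber of a simple singularity, of complex dimension $n\ge3$. Then every closed connected exact Lagrangian $L\subset X$ is a homotopy sphere. Over any algebraically closed field, $L$ is isomorphic in the Fukaya category to a shift of a vanishing cycle.
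\end{theorem}

Thus $L$ is homeomorphic to $S^n$, and diffeomorphic to it when $n=3$. We also find that the homology classes of pairwise disjoint closed connected exact Lagrangians always form part of a basis of $H_n(X;\Z)$.

Let us recall what was known. In type $A_1$, the theorem is the outcome of work of Fukaya--Seidel--Smith \cite{FSS}, Nadler \cite{Nadler}, Abouzaid \cite{Ab-nearby}, and Kragh and Abouzaid \cite{Kragh}; the last of these removed the hypothesis that the Maslov class vanish. For $n=2$, Ritter showed that the exact Lagrangians are spheres \cite{Ritter}, and Ishii--Ueda--Uehara classified the spherical objects in type $A$ \cite{IUU}.

For $n\ge3$ and other diagrams, the closest result is due to Abouzaid and Smith \cite{AS}: in type $A_2$, a closed exact Lagrangian \emph{with vanishing Maslov class} is a \emph{homology} sphere, and is Floer-theoretically a vanishing cycle. In type $A_m$, Seidel and Solomon excluded aspherical Lagrangians \cite{SS}, and Seidel showed that Lagrangian homology spheres are not null-homologous \cite{Seidel-spheres}. In type $A_m$ with $n=3$, Ganatra and Pomerleano showed that an oriented $L$ is a product of a circle and a surface, or a possibly empty connected sum of copies of $S^1\times S^2$ \cite{GP}. For recent work on the compact Fukaya categories of general plumbings, see \cite{JKL}. To our knowledge, for $n\ge 3$ the vanishing of the Maslov class was open already in type $A_2$.

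Our method comes from Hu and Shende \cite{HS}. They consider a Weinstein manifold whose Fukaya category is $\Perf(A)$ for a commutative ring $A$. Viterbo restriction to a Weinstein subdomain is then a categorical localization of $\Mod_A$. Using Neeman's classification \cite{Neeman} and a finiteness property of symplectic cohomology, they show that it is an ordinary localization of rings \cite[Theorems 3.11 and 4.1]{HS}. They use this to compute the Fukaya category of a known subdomain. We apply the same idea to an unknown subdomain, the Weinstein neighborhood of $L$, whose Fukaya category records the based loop space of $L$. The commutative ring is replaced by the following algebra.

\begin{definition}\label{def:ginzburg}
Let $Q$ be a quiver of type $A$, $D$ or $E$ with vertex set $Q_0$, let $n\ge3$, and let $k$ be an algebraically closed field. Adjoin to $Q$ a reversed arrow $a^*$ of degree $2-n$ for each arrow $a$, and a loop $z_i$ of degree $1-n$ at each vertex $i$. The \emph{Ginzburg algebra} $\Gamma$ is the resulting graded path algebra, with
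\[
 da=da^*=0,\qquad dz_i=\sum_a e_i(aa^*-a^*a)e_i .
\]
\end{definition}

For a dg algebra $B$ we write $\Mod_B$ for the unbounded derived category of right modules. We call $B$ \emph{connective} if $H^{>0}(B)=0$. A \emph{localization} is a colimit-preserving linear functor $q$ whose right adjoint $r$ is fully faithful. If $q$ preserves compact objects, then $r$ preserves colimits.

The counterpart of the result of Hu and Shende is:

\begin{theorem}[\ref{thm:localization}]\label{thm:intro-localization}
Let $q:\Mod_\Gamma\to\Mod_B$ be a localization preserving compact objects, with $B$ connective. After a finite sequence of silting mutations, $q$ is the quotient by the projective modules at some of the vertices. The algebra $H^0(B)$ is finite dimensional, and its simple modules are $n$-spherical objects of $\Mod_B$.
\end{theorem}

The finiteness which drives the proof is that of the set of tilts of a heart \cite{AMY}. We follow the strategy of Hara and Wemyss \cite{HW} for moving a collection of bricks into a heart; compare also \cite{BDL}. For finite dimensional modules this part is essentially theirs. Together with \cite{KQ}, it already shows that Lagrangians with vanishing Maslov class are homology spheres. However, a group may have no nontrivial finite dimensional representation, so to reach $\pi_1(L)$ we must allow local systems of infinite rank, as Abouzaid did for cotangent bundles \cite{Ab-nearby}. This is where it matters that Viterbo restriction is a localization. For finite dimensional algebras, the analogous statements about large bricks and ring epimorphisms are due to Sentieri \cite{Sentieri} and to Angeleri H\"ugel--Marks--Vit\'oria \cite{AHMV}.

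Connectivity cannot be dropped from Theorem \ref{thm:intro-localization} (Example \ref{ex:periodic}), and it is exactly what fails when $L$ has nonzero Maslov class. We rule this out by a second argument, which ignores gradings.

\begin{theorem}[\ref{thm:betti}]\label{thm:intro-betti}
Let $k$ have characteristic two, and let $L$ be a closed connected $n$-manifold. Suppose that, after forgetting gradings, modules over the chains on the based loop space of $L$ form a compact-preserving localization of modules over $\Gamma$. Then $H^1(L;\Z)=0$.
\end{theorem}

A nonzero class in $H^1(L;\Z)$, together with a Poincar\'e dual class, gives a two-parameter family of local systems whose two tangent vectors have nonzero product. On the other hand, representations of $Q$ have no moduli, and this forces all such products to vanish for families of $\Gamma$-modules. The model for this argument is Lusztig's proof that the nilpotent variety of a quiver is Lagrangian \cite{Lusztig}.

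\begin{remark}
Some hypothesis on the singularity is necessary: for $n=2$, Keating found exact tori in the Milnor fibers of all non-simple singularities \cite{Keating}. We prove nothing about the Hamiltonian isotopy class of $L$, nor about its smooth structure in dimensions where exotic spheres may exist.
\end{remark}

Gradings are cohomological, and $\Hom$ means morphisms of degree zero in the derived category.

{\bf AI Statement.} This article was written by an AI system, taking \cite{HS} as its starting point.

\section{Hearts and bricks}\label{sec:hearts}

The algebra $\Gamma$ is connective and finite dimensional in each degree. So the morphism spaces in $\Perf(\Gamma)$ are finite dimensional. We say a module is \emph{bounded} if its cohomology vanishes in all but finitely many degrees, and \emph{finite dimensional} if its total cohomology is.

\subsection{Recollections on silting objects}

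An object $T\in\Perf(\Gamma)$ is \emph{silting} if it generates $\Perf(\Gamma)$ as a thick subcategory and $\Hom(T,T[p])=0$ for $p>0$. We take $T$ without repeated summands; then $T=\bigoplus_{i\in Q_0}T_i$ with the $T_i$ indecomposable \cite{AI}.

The functor $\RHom(T,-)$ identifies $\Mod_\Gamma$ with modules over the connective dg algebra $\RHom(T,T)$. We obtain a t-structure $(\Mod_T^{\le0},\Mod_T^{\ge0})$ on $\Mod_\Gamma$, with cohomology functors
\[
 H^p_T(M)=\Hom(T,M[p]).
\]
Its heart is the category of \emph{all} modules over the finite dimensional algebra $\Lambda_T=\End(T)$. We write $S_i$ for the simple object of the heart with $\Hom(T_i,S_i)\ne0$. Every object of the heart has a finite filtration by direct sums of the $S_i$. In particular, a nonzero object of the heart has a simple subobject and a simple quotient. Boundedness and finite dimensionality can be tested with any $T$.

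Let $T_i\to U$ be a minimal left approximation of $T_i$ by sums of the $T_j$, $j\ne i$, and let $T_i'$ be its cone. Replacing $T_i$ by $T_i'$ gives another silting object $\mu_iT$, the \emph{mutation} of $T$ at $i$ \cite{AI}. We call $T$ \emph{reachable} if it is obtained from a shift of $\Gamma$ by finitely many mutations.

\begin{lemma}\label{lem:mutation}
We have
\[
 \Mod_{\mu_iT}^{\le0}=\{M\in\Mod_T^{\le0}:\Hom(M,S_i)=0\},
 \qquad
 \Mod_T^{\ge0}\subset\Mod_{\mu_iT}^{\ge0}.
\]
\end{lemma}
\begin{proof}
Suppose $\Hom(T_j,M[p])=0$ for all $j\ne i$ and $p>0$. The triangle $T_i\to U\to T_i'$ gives
\[
 \begin{aligned}
 \Hom(T_i',M[p+1])&\cong\Hom(T_i,M[p])\qquad(p>0),\\
 \Hom(T_i',M[1])&\cong\coker\bigl(\Hom(U,M)\to\Hom(T_i,M)\bigr).
 \end{aligned}
\]
By the approximation property, the cokernel is the largest quotient of $H_T^0(M)$ supported at the vertex $i$. It vanishes if and only if $S_i$ is not a quotient of $H^0_T(M)$. This proves the equality. The inclusion follows by taking right orthogonals.
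\end{proof}

On finite dimensional modules, then, mutation is the simple tilt at $S_i$. So reachable silting objects give hearts in the principal component of the exchange graph studied by King and Qiu. We will use the following two results.

\begin{theorem}\label{thm:known}
Let $T$ be reachable.
\begin{enumerate}
\item \textup{(Adachi--Mizuno--Yang \cite{AMY}.)} Up to isomorphism, only finitely many silting objects $T'$ satisfy
$\Mod_T^{\le-1}\subset\Mod_{T'}^{\le0}\subset\Mod_T^{\le0}$.
\item \textup{(King--Qiu \cite[Section 8]{KQ}.)} Up to shift, each $S_i$ is obtained from a vertex simple of $\Gamma$ by spherical twists in the vertex simples and their inverses. In particular,
\[
 \Ext^*(S_i,S_i)\cong H^*(S^n;k).
\]
For $i\ne j$, the space $\Ext^*(S_i,S_j)$ is nonzero in at most one degree.
\end{enumerate}
\end{theorem}

In the terminology of those articles, (i) follows from the silting-discreteness of $\Perf(\Gamma)$, and the last assertion of (ii) says that the heart is monochromatic.

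\subsection{Bounded bricks are simple}

In the next statement the modules may have infinite dimensional cohomology.

\begin{proposition}\label{prop:bricks}
Let $M_1,\ldots,M_s$ be nonzero bounded $\Gamma$-modules such that:
\begin{enumerate}
\item $\Ext^{p}(M_a,M_b)=0$ for all $a,b$ and all $p<0$;
\item $\Hom(M_a,M_b)=0$ for $a\ne b$, and each $\End(M_a)$ is a division ring.
\end{enumerate}
Then $M_1,\ldots,M_s$ are distinct simple objects in the heart of a reachable silting object. In particular they are finite dimensional, and $s\le|Q_0|$.
\end{proposition}
\begin{proof}
For a reachable $T$ and an integer $c\ge0$, consider the condition
\begin{equation}\label{eq:range}
 M_a\in\Mod_T^{\le0}\cap\Mod_T^{\ge-c}\qquad(1\le a\le s).
\end{equation}
It holds for a suitable shift of $\Gamma$ and some $c$. We fix $c$ and improve $T$.

A \emph{move} at $T$ consists of a simple object $S=S_i$ of its heart and a nonzero morphism
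\[
 \iota:S\longrightarrow N:=M_b[-c]
\]
for some $b$. When $c=0$, we also require that $\iota$ not be an isomorphism. Since $N\in\Mod_T^{\ge0}$, the map $S\to H_T^0(N)$ is injective. The result of the move is $\mu_iT$.

We first check that a move preserves \eqref{eq:range}. By Lemma \ref{lem:mutation}, it is enough to see that $\Hom(M_a,S)=0$ for every $a$. A nonzero map $M_a\to S$ is surjective on $H^0_T$, so its composite with $\iota$ is nonzero. For $c>0$ this contradicts (i). For $c=0$, the composite is an isomorphism by (ii). Then $\iota$ is surjective as well as injective, which was excluded.

Next we check that every sequence of moves is finite. Let $T^\circ$ be its starting point. We claim that each $T$ in the sequence satisfies
\begin{equation}\label{eq:floor}
 \Mod_{T^\circ}^{\le-1}\subset\Mod_T^{\le0}.
\end{equation}
Suppose this holds for $T$, and make a move at $T$. Taking orthogonals in \eqref{eq:floor} gives $\Mod_T^{\ge0}\subset\Mod_{T^\circ}^{\ge-1}$. The cone $C$ of $\iota$ lies in $\Mod_T^{\ge0}$, because $H^0_T(\iota)$ is injective. Hence $C[-1]\in\Mod_{T^\circ}^{\ge0}$. Also $N\in\Mod_{T^\circ}^{\ge0}$, by \eqref{eq:range} for $T^\circ$. The triangle $C[-1]\to S\to N$ now shows that $S\in\Mod_{T^\circ}^{\ge0}$. So $S$ receives no nonzero map from an object of $\Mod_{T^\circ}^{\le-1}$, and Lemma \ref{lem:mutation} gives \eqref{eq:floor} for $\mu_iT$. This proves the claim. Each move strictly shrinks $\Mod_T^{\le0}$, since it removes $S$. By Theorem \ref{thm:known}(i), the sequence stops.

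We arrive at some $T$ satisfying \eqref{eq:range} and admitting no move. If $c>0$, no $H_T^{-c}(M_b)$ has a simple subobject. These modules therefore vanish, and we may replace $c$ by $c-1$ and begin again. If $c=0$, each $M_b$ lies in the heart and has a simple subobject, whose inclusion must be an isomorphism. The $M_b$ are distinct by (ii).
\end{proof}

\section{When localizations delete vertices}\label{sec:localization}

For a connective dg algebra $B$, we regard ordinary $H^0(B)$-modules as the objects in the heart of the standard t-structure on $\Mod_B$.

\begin{theorem}\label{thm:localization}
Let $B$ be a connective dg algebra over $k$. Let $q:\Mod_\Gamma\to\Mod_B$ be a localization preserving compact objects, with right adjoint $r$. Then there are a reachable silting object $T$ and a subset $I\subset Q_0$ such that:
\begin{enumerate}
\item $r$ gives a bijection from the simple $H^0(B)$-modules to the $S_i$ with $i\in I$;
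\item the essential image of $r$ is
\[
 \mathcal V=\{M\in\Mod_\Gamma:\RHom(T_j,M)=0\text{ for all }j\notin I\};
\]
\item $H^0(B)$ is Morita equivalent to the quotient $\overline\Lambda$ of $\Lambda_T$ by the ideal generated by the idempotents $e_j$, $j\notin I$. In particular, $H^0(B)$ is finite dimensional.
\end{enumerate}
\end{theorem}
\begin{proof}
For any $H^0(B)$-module $E$, the complex underlying $r(E)$ is $\RHom_B(q\Gamma,E)$. This is bounded, because $q\Gamma$ is perfect.

Take finitely many pairwise non-isomorphic simple $H^0(B)$-modules. They have no negative extensions in $\Mod_B$, and they satisfy Schur's lemma. Since $r$ is fully faithful, their images satisfy the hypotheses of Proposition \ref{prop:bricks}. It follows that $H^0(B)$ has at most $|Q_0|$ simple modules. Applying the proposition to all of them at once gives $T$, $I$ and (i).

Let $j\notin I$. For every simple $H^0(B)$-module $E$ we have
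\[
 \RHom_B(qT_j,E)=\RHom_\Gamma(T_j,rE)=0.
\]
Suppose the perfect module $qT_j$ were nonzero. As $B$ is connective, $qT_j$ would have a highest nonzero cohomology group, in some degree $m$, and this group would be finitely generated over $H^0(B)$. A simple quotient $E$ of it would give a nonzero map $qT_j\to E[-m]$. Thus $qT_j=0$, and the image of $r$ is contained in $\mathcal V$.

The category $\mathcal V$ consists of those $M$ for which every $H^p_T(M)$ is a $\overline\Lambda$-module. Any $\overline\Lambda$-module has a finite filtration by direct sums of the $S_i$, $i\in I$. The functor $r$ is fully faithful and preserves direct sums, so
\begin{equation}\label{eq:heart}
 \text{every $\overline\Lambda$-module is $r(E)$ for an $H^0(B)$-module $E$.}
\end{equation}
Hence all bounded objects of $\mathcal V$ are in the image of $r$. That image is closed under limits and colimits. A module over a connective dg algebra is the colimit of its truncations $\tau^{\le m}$, and each of these is the limit of its bounded truncations. Applying this to $\RHom(T,T)$ proves (ii).

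Finally, let $E$ be any $H^0(B)$-module. Then $r(E)$ is a bounded object of $\mathcal V$. By \eqref{eq:heart}, its Postnikov tower for $T$ has layers $r(E_p)[-p]$ for some $H^0(B)$-modules $E_p$. By full faithfulness, this tower comes from a Postnikov tower of $E$. Therefore $E_p=0$ for $p\ne0$, and $r(E)$ is a $\overline\Lambda$-module. Together with \eqref{eq:heart}, this says that $r$ restricts to a $k$-linear equivalence from $H^0(B)$-modules to $\overline\Lambda$-modules, which is (iii).
\end{proof}

\begin{corollary}\label{cor:simples}
In the situation of Theorem \ref{thm:localization}, let $E$ and $E'$ be non-isomorphic simple $H^0(B)$-modules, or let $E$ be a single such module. Then $\Ext_B^*(E,E)\cong H^*(S^n;k)$, and $\Ext^*_B(E,E')$ is nonzero in at most one degree.
\end{corollary}
\begin{proof}
Combine Theorem \ref{thm:localization}(i), Theorem \ref{thm:known}(ii), and the full faithfulness of $r$.
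\end{proof}

\begin{example}\label{ex:periodic}
In type $A_1$ we have $\Gamma=k[z]$, with $\deg z=1-n$. Extension of scalars to $k[z^{\pm1}]$ is a localization preserving compact objects. It is neither zero nor an equivalence, so it does not delete vertices. Its target has no nonzero bounded module.
\end{example}

\section{Two-parameter families}\label{sec:families}

In this section $k$ has characteristic two. We put
\[
 k_t=k[t^{\pm1}],\qquad K=k(\xi,\eta),\qquad K_t=K[t^{\pm1}],\qquad\deg t=1.
\]
These are commutative dg algebras with zero differential, and tensoring with $k_t$ amounts to forgetting gradings. The \emph{rank} of a dg module over $K_t$ is the dimension of its $H^0$ over $K$.

\subsection{Kodaira--Spencer classes}

Let $\partial$ be a $k$-linear derivation of $K$, extended to $K_t$ by $\partial t=0$. Let $J_\partial=K_t[\epsilon]/\epsilon^2$, with $K_t$ acting on the left in the usual way and on the right through $c\mapsto c+\epsilon\,\partial c$. This is an extension of the diagonal $K_t$-bimodule by itself, on which $k_t$ acts centrally.

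Let $A$ be a dg algebra over $k_t$, and $M$ a module over $A_K:=A\otimes_{k_t}K_t$. The triangle
\[
 M\longrightarrow J_\partial\otimes_{K_t}M\longrightarrow M\longrightarrow M[1]
\]
defines a class $\kappa_\partial(M)\in\Ext^1_{A_K}(M,M)$. We write $\kappa_\xi$ and $\kappa_\eta$ for the classes of $\partial/\partial\xi$ and $\partial/\partial\eta$.

\begin{lemma}\label{lem:KS}
\leavevmode
\begin{enumerate}
\item Let $G:\Mod_A\to\Mod_{A'}$ be a $k_t$-linear functor preserving colimits. The induced functor $\Mod_{A_K}\to\Mod_{A'_K}$ carries $\kappa_\partial(M)$ to $\kappa_\partial(GM)$.
\item If $M\cong M_0\otimes_{k_t}K_t$ for an $A$-module $M_0$, then $\kappa_\partial(M)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functor $G$ is the tensor product with a bimodule, so it commutes with $J_\partial\otimes_{K_t}-$. In (ii), the middle term of the triangle is $J_\partial\otimes_{k_t}M_0$, and $J_\partial$ splits as a left $K_t$-module.
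\end{proof}

\subsection{Families of modules over the Ginzburg algebra}

\begin{lemma}\label{lem:ghost}
Let $M$ be a module over $\Gamma\otimes_kK_t$. If $\alpha,\beta\in\Ext^*(M,M)$ both become zero after restriction to $kQ\otimes_kK_t$, then $\beta\alpha=0$.
\end{lemma}
\begin{proof}
Put $A=kQ$. Let $\Theta\subset\Gamma$ be the $A$-subbimodule generated by the arrows $a^*$ and the loops $z_i$. It is projective as a graded bimodule and is preserved by $d$, and $\Gamma$ is the tensor algebra of $\Theta$ over $A$. So there is an exact sequence of dg bimodules
\[
 0\longrightarrow\Gamma\otimes_A\Theta\otimes_A\Gamma
 \longrightarrow\Gamma\otimes_A\Gamma\longrightarrow\Gamma\longrightarrow0,
\]
and hence a triangle
\[
 M\otimes_A\Gamma\longrightarrow M\xrightarrow{\ \delta\ }(M\otimes_A\Theta\otimes_A\Gamma)[1].
\]
Both outer terms are induced from $A\otimes_kK_t$. By adjunction, a morphism which restricts to zero kills every map out of an induced module. So $\alpha$ kills the first arrow, and $\alpha=\alpha'\delta$ for some $\alpha'$. For the same reason, $\beta\alpha'=0$.
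\end{proof}

\begin{proposition}\label{prop:isotropic}
If $M$ is a module over $\Gamma\otimes_kK_t$ of finite rank, then
\[
 \kappa_\xi(M)\,\kappa_\eta(M)=0.
\]
\end{proposition}
\begin{proof}
Restrict $M$ to $kQ\otimes_kK_t=KQ[t^{\pm1}]$, and put $H=H^0(M)$. This is a finite dimensional representation of $Q$ over $K$. Choose a projective resolution $0\to P_1\to P_0\to H\to0$, and lift the surjection to a morphism $P_0[t^{\pm1}]\to M$. Its fiber has projective cohomology $P_1[t^{\pm1}]$, so is isomorphic to $P_1[t^{\pm1}]$. A morphism out of this module is determined by its effect on cohomology. Therefore $M\cong H[t^{\pm1}]$ over $KQ[t^{\pm1}]$.

By Gabriel's theorem, the indecomposable representations of $Q$ over any field are indexed by the positive roots, and are defined over the prime field. So $H\cong H_0\otimes_kK$ for a representation $H_0$ over $k$. By both parts of Lemma \ref{lem:KS}, the classes $\kappa_\xi(M)$ and $\kappa_\eta(M)$ restrict to zero. Now apply Lemma \ref{lem:ghost}.
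\end{proof}

\subsection{Families of local systems}

For a connected finite complex $Z$, write $\mathcal C(Z)=C_{-*}(\Omega Z;k)$ for the dg algebra of chains on its based loop space. Modules over $\mathcal C(Z)\otimes_kK_t$ are the derived local systems of $K_t$-modules on $Z$.

\begin{proposition}\label{prop:symplectic}
Let $L$ be a closed connected smooth manifold of dimension $n\ge3$, with $H^1(L;\Z)\ne0$. Then there is a module $E$ over $\mathcal C(L)\otimes_kK_t$, of rank one, with
\[
 \kappa_\xi(E)\,\kappa_\eta(E)\ne0.
\]
\end{proposition}
\begin{proof}
We first map $L$ to a sphere bundle over the circle. Choose a surjection $x:\pi_1(L)\to\Z$ and an embedded loop $\gamma$ with $x(\gamma)=1$. Let $\nu$ be the normal bundle of $\gamma$, and identify a closed tubular neighborhood $U$ of $\gamma$ with the disk bundle of $\nu$. By homotopy extension, $x$ is represented by a map $\theta:L\to\gamma\cong S^1$ which is the bundle projection on $U$.

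Let $P\to S^1$ be the fiberwise one-point compactification of $\nu$, and $s_\infty$ its section at infinity. Define $f:L\to P$ to be the fiberwise collapse on $U$, and $s_\infty\circ\theta$ outside $U$. This map has degree one modulo two. By Poincar\'e duality,
\begin{equation}\label{eq:injective}
 f^*:H^*(P;k)\longrightarrow H^*(L;k)\quad\text{is injective.}
\end{equation}

We now compute on $P$. The algebra $\mathcal C(S^{n-1})$ is quasi-isomorphic to the free algebra $k[v]$, with $\deg v=2-n$. Since $P\to S^1$ has a section, $\mathcal C(P)$ is the crossed product of this algebra by $\Z$, acting through the monodromy. Up to homotopy, an endomorphism of a free algebra on one closed generator is determined by the cohomology class of the image of that generator. The monodromy sends $v$ to $\pm v=v$, so
\[
 \mathcal C(P)\simeq k[u^{\pm1},v],\qquad\deg u=0.
\]

Let $E_P$ be $K_t$, with $u$ acting by $\xi$ and $v$ acting by $\eta\,t^{2-n}$. It is the quotient of $K_t[u^{\pm1},v]$ by the regular sequence
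\[
 u-\xi,\qquad v-\eta\,t^{2-n}.
\]
The Koszul resolution identifies $\Ext^*(E_P,E_P)$ with an exterior algebra over $K_t$ on two generators, dual to these equations. On the extension defining $\kappa_\xi$, the elements $u,v$ act by $\xi+\epsilon$ and $\eta\,t^{2-n}$. On the extension defining $\kappa_\eta$, they act by $\xi$ and $(\eta+\epsilon)t^{2-n}$. So $\kappa_\xi(E_P)$ and $\kappa_\eta(E_P)$ are the two generators, up to powers of $t$. Their product is nonzero.

Put $E=f^*E_P$. For a local system of rank one on a finite complex $Z$, the unit map from the constant system $K_t$ to its local system of endomorphisms is an isomorphism on stalks. Its Ext algebra is therefore $H^*(Z;k)\otimes_kK_t$, compatibly with pullback. By \eqref{eq:injective}, the map $\Ext^*(E_P,E_P)\to\Ext^*(E,E)$ is injective. Lemma \ref{lem:KS}(i) finishes the proof.
\end{proof}

\begin{theorem}\label{thm:betti}
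Let $L$ be a closed connected smooth manifold of dimension $n$. Suppose there is a $k_t$-linear localization
\[
 q:\Mod_{\Gamma\otimes_kk_t}\longrightarrow\Mod_{\mathcal C(L)\otimes_kk_t}
\]
preserving compact objects. Then $H^1(L;\Z)=0$.
\end{theorem}
\begin{proof}
Suppose not, and take $E$ as in Proposition \ref{prop:symplectic}. The right adjoint $r$ is $k_t$-linear and preserves colimits. It remains fully faithful after extending scalars to $K_t$, since the counit $qr\to\mathrm{id}$ remains an equivalence. By Lemma \ref{lem:KS}(i), the module $M=r(E)$ has $\kappa_\xi(M)\kappa_\eta(M)\ne0$.

The complex underlying $M$ is $\RHom(q(\Gamma\otimes_kk_t),E)$. The first argument is perfect and $E$ has rank one, so $M$ has finite rank. This contradicts Proposition \ref{prop:isotropic}.
\end{proof}

\section{Exact Lagrangians in simple Milnor fibers}\label{sec:lagrangians}

Let $X$ be the Milnor fiber of the simple singularity of type $Q$, of complex dimension $n\ge3$. It is Weinstein, and is the completion of the plumbing of copies of $T^*S^n$ along $Q$. Since $X$ is $2$-connected and stably parallelizable as a complex manifold, it has a unique grading structure up to homotopy, and its only background class is zero. For a Weinstein manifold $W$ with such data, $\Fuk(W;k)$ denotes the category of perfect modules over its wrapped Fukaya category.

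\subsection{Recollections from Floer theory}

We use three results.

\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F:plumbing}
For every field $k$, the cocores generate $\Fuk(X;k)$ \cite{CDGG,GPS-descent}, and their endomorphism algebra is quasi-isomorphic to $\Gamma$, with the $i$th cocore corresponding to $e_i\Gamma$ \cite{KL}. (Over $\C$, see also \cite{LU}.) Thus $\Fuk(X;k)\simeq\Perf(\Gamma)$.

\item\label{F:viterbo}
Let $W_0\subset W$ be a Liouville subdomain, carrying the restricted grading and orientation data. If $W_0$ and $W$ are each Weinstein, then Viterbo restriction $\Fuk(W;k)\to\Fuk(W_0;k)$ is a homological epimorphism \cite{Sylvan}. Equivalently, the induced functor on module categories is a localization preserving compact objects. The complement $W\setminus W_0$ need not be Weinstein.

\item\label{F:fiber}
For a closed connected manifold $L$, a cotangent fiber $F$ generates $\Fuk(T^*L;k)$. Suppose that $L$ is spin and the background class is zero, or that $k$ has characteristic two. Then, for the standard grading, $CW^*(F,F)\simeq C_{-*}(\Omega L;k)$ \cite{Ab-fiber,Ab-loops,GPS-microlocal}.
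\end{enumerate}

Let $L\subset X$ be a closed connected exact Lagrangian. After adding a compactly supported exact form to the Liouville form, a Weinstein neighborhood $D^*L$ is a Liouville subdomain of $X$. These results then give a localization preserving compact objects,
\begin{equation}\label{eq:viterbo}
 q:\Mod_\Gamma\longrightarrow\Mod_B,\qquad B=CW^*(F,F).
\end{equation}
Here $B$ is graded by the grading structure restricted from $X$. This differs from the standard one on $T^*L$ by the Maslov class of $L$, an element of $H^1(L;\Z)$.

\subsection{Proof of Theorem \ref{thm:main}}

\begin{lemma}\label{lem:maslov}
We have $H^1(L;\Z)=0$. In particular, the Maslov class of $L$ vanishes.
\end{lemma}
\begin{proof}
Take $k=\overline{\F}_2$. Changing the grading structure changes the degrees of the generators of the wrapped Floer complexes, but not the operations. Multiplying each generator by the appropriate power of $t$, we obtain from \ref{F:fiber} a quasi-isomorphism of algebras over $k_t$,
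\[
 B\otimes_kk_t\simeq C_{-*}(\Omega L;k)\otimes_kk_t .
\]
Tensor \eqref{eq:viterbo} with $k_t$ and apply Theorem \ref{thm:betti}.
\end{proof}

\begin{theorem}\label{thm:sphere}
Every closed connected exact Lagrangian $L\subset X$ is a homotopy sphere.
\end{theorem}
\begin{proof}
Put $\pi=\pi_1(L)$. By Lemma \ref{lem:maslov}, the grading induced on $T^*L$ is the standard one. Whenever \ref{F:fiber} applies, we therefore have $B\simeq C_{-*}(\Omega L;k)$. This algebra is connective, and
\begin{equation}\label{eq:cohomology}
 H^0(B)=k[\pi],\qquad\Ext_B^*(k,E)=H^*(L;E)
\end{equation}
for each $k[\pi]$-module $E$.

First take $k=\overline{\F}_2$. By Theorem \ref{thm:localization}(iii), the algebra $k[\pi]$ is finite dimensional, so $\pi$ is finite. Corollary \ref{cor:simples}, applied to the trivial module, gives $H^*(L;\F_2)\cong H^*(S^n;\F_2)$. As $n\ge3$, both $w_1(L)$ and $w_2(L)$ vanish, and $L$ is spin.

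We may now take $k=\overline{\F}_p$ for any prime $p$. The same corollary gives $H^*(L;\F_p)\cong H^*(S^n;\F_p)$. So $L$ is an integral homology sphere, and in particular $\chi(L)\ge0$.

Suppose $\pi$ is nontrivial, and let $p$ divide its order. The trivial module over $k[\pi]$ is not projective. A simple quotient $E$ of the kernel of its projective cover satisfies
\[
 H^1(L;E)=\Ext^1_{k[\pi]}(k,E)\ne0.
\]
Since $H^1(L;k)=0$, the module $E$ is not trivial. By Corollary \ref{cor:simples} and \eqref{eq:cohomology}, $H^*(L;E)$ is concentrated in degree one. Its Euler characteristic is then negative. But this Euler characteristic equals $\chi(L)\dim E\ge0$, a contradiction.

Thus $L$ is a simply connected integral homology sphere, hence a homotopy sphere.
\end{proof}

In particular, $L$ admits a grading and a spin structure, and so defines an object of $\Fuk(X;k)$ for every field $k$.

\begin{corollary}\label{cor:cycles}
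Let $L_1,\ldots,L_s\subset X$ be pairwise disjoint closed connected exact Lagrangians, and let $k$ be algebraically closed.
\begin{enumerate}
\item Each $L_a$ is isomorphic in $\Fuk(X;k)$ to a shift of a vanishing cycle, and has the homology class of that vanishing cycle up to sign.
\item The classes $[L_1],\ldots,[L_s]$ form part of a basis of $H_n(X;\Z)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $M_a$ be the $\Gamma$-module corresponding to $L_a$ under \ref{F:plumbing}. It is finite dimensional, since $L_a$ is compact. Moreover,
\[
 \Ext^*(M_a,M_a)=H^*(L_a;k),\qquad\Ext^*(M_a,M_b)=0\quad(a\ne b).
\]
By Proposition \ref{prop:bricks}, the $M_a$ are distinct simple objects in the heart of a reachable silting object.

Each core of the plumbing meets one cocore once and misses the others. So the cores correspond, up to shift, to the vertex simples of $\Gamma$. Dehn twists act on closed exact Lagrangians by the spherical twists \cite[Section 17]{Seidel-book}. The isomorphism in (i) now follows from Theorem \ref{thm:known}(ii).

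The Euler characteristic of the Floer complex with a cocore is, up to a universal sign, the intersection number with that cocore. These numbers identify the Grothendieck group of finite dimensional $\Gamma$-modules with $H_n(X;\Z)$, and send $[M_a]$ to $\pm[L_a]$. This gives the rest of (i). The simple objects of the heart of any silting object form a basis of this Grothendieck group, which gives (ii).
\end{proof}

\begin{remark}
Part (ii) used only the vanishing of Floer cohomology, so it is enough that each pair $L_a,L_b$ can be separated by a Hamiltonian isotopy. For spheres in odd dimensional conic bundles, the methods of \cite{Seidel-disjoinable} show that the classes span a subspace of rank at least $s/2$ \cite{GP}. In the simple Milnor fibers the rank is $s$.
\end{remark}

\end{document}
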